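# Polyhedral resolutions of manifolds and the Alexandroff–Borsuk problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ there are compact topological $n$-manifolds that cannot be triangulated. The Alexandroff–Borsuk manifold problem asks whether such a manifold still admits, for each $\varepsilon>0$, an $\varepsilon$-map onto an $n$-dimensional polyhedron that is a homotopy equivalence. Cencelj, Karimov and Repovš confirmed this for the examples of Freedman, Galewski–Stern and Manolescu. We solve the problem for all compact manifolds, with one polyhedron serving for all $\varepsilon$. More precisely, we show that every compact $n$-manifold is the image of a compact $n$-dimensional polyhedron under a cell-like map that is one-to-one over the complement of a closed set of codimension at least $4$.

---

Let $M$ be a compact topological $n$-manifold, possibly with boundary, with a fixed metric. A map $f\colon M\to P$ is an *$\varepsilon$-map* if its point-inverses have diameter less than $\varepsilon$. By Alexandroff's theorem [Al], $M$ admits $\varepsilon$-maps onto $n$-dimensional polyhedra for every $\varepsilon>0$. Borsuk [Bo] asked whether every compact ANR has the homotopy type of a compact polyhedron. This was proved for manifolds by Kirby and Siebenmann [KS], and in general by West [We].

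The *Alexandroff–Borsuk manifold problem*, as formulated in [CKR], asks for both properties at once: is there, for each $\varepsilon>0$, an $\varepsilon$-map of $M$ onto a compact $n$-dimensional polyhedron that is a homotopy equivalence? In its strong version, the polyhedron must not depend on $\varepsilon$.

There is nothing to prove if $M$ is triangulable, in particular if $n\le 3$ [Mo]. However, Freedman's $E_8$ manifold is not triangulable, as Casson showed, and non-triangulable manifolds exist in each dimension $n\ge5$ by the work of Galewski–Stern [GS], Matumoto [Mat] and Manolescu [Man]. Cencelj, Karimov and Repovš solved the problem for the standard examples coming from these works, and left the general case open [CKR; §5]. Fine handle decompositions suggest an approach to the weaker version when $n\ne4$, but their complexity grows as $\varepsilon\to0$.

Recall that a compactum in an ANR is *cell-like* if it is nonempty and null-homotopic in each of its neighborhoods. A proper map is *cell-like* if all its point-inverses are. Such a map between locally compact finite-dimensional ANRs is a homotopy equivalence over every open set [Lac]. In the compact case it has homotopy inverses that are arbitrarily close to being sections [Ha].

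**Definition.** A *(polyhedral) resolution* of an $n$-manifold $V$ is a proper cell-like map $p\colon P\to V$, where $P$ is a locally compact polyhedron of dimension $n$, such that $p$ is one-to-one over the complement of a closed set of dimension at most $n-4$.

**Example 1.** A closed manifold $M$ has a normal disk bundle in a Euclidean space of high dimension, and its total space is a PL manifold [KS; Essay III]. The projection is thus a cell-like map of a polyhedron onto $M$. What makes resolutions hard to find is the restriction on the dimension.

**Example 2.** A closed connected $4$-manifold $X$ is smoothable in the complement of a point [Q1]. By Lemma 1 below, it therefore has a resolution with at most one nondegenerate point-inverse. Multiplying by a PL manifold $Y$, we get a resolution of $X\times Y$.

**Theorem 1.** *Every compact topological manifold has a polyhedral resolution.*

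**Corollary.** *For every compact $n$-manifold $M$ there is a compact $n$-dimensional polyhedron $P$ such that for each $\varepsilon>0$ some $\varepsilon$-map of $M$ onto $P$ is a homotopy equivalence.*

*Proof.* We may assume $n\ge1$. Let $p\colon P\to M$ be a resolution. Choose $\delta>0$ so that every $2\delta$-ball of $M$ lies in a connected open set of diameter less than $\varepsilon/2$. Let $f$ be a homotopy inverse of $p$ such that $pf$ is $\delta$-close to the identity. It remains to make $f$ surjective.

Triangulate $P$ so that $\operatorname{diam}p(\sigma)<\delta$ for each simplex $\sigma$. Pick points $x_\sigma\in p(\sigma)$ and pairwise disjoint closed $n$-balls $B_\sigma\subset M$ in their $\delta$-neighborhoods. Then $p(\sigma)\cup B_\sigma\cup pf(B_\sigma)$ lies in a connected open set $U$ of diameter less than $\varepsilon/2$, and $p^{-1}(U)$ is path connected.

Deform $f$ on $B_\sigma$, relative to the boundary and within $f(B_\sigma)$, so that it is constant on a smaller concentric ball. Then let each radius of that ball, traversed inwards, run along one and the same path in $p^{-1}(U)$ whose image contains $\sigma$. The resulting map $f'$ is onto and homotopic to $f$, and $pf'$ is $\varepsilon/2$-close to the identity. Hence $f'$ is an $\varepsilon$-map. ∎

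*Remark.* The preimages under $f'$ of the open vertex stars of a fine triangulation of $P$ form a cover of small mesh. Its nerve is that triangulation, and $f'$ is a canonical map to the nerve. Thus $M$ has arbitrarily fine open covers of order $n+1$ whose nerves are all PL homeomorphic, and whose canonical maps are homotopy equivalences. By [MS], a connected $M$ is also an inverse limit of copies of $P$.

The proof of Theorem 1 reduces the general case to that of Example 2, one stratum at a time. We cut $M$ by a fine cubical grid (§2). We then give each stratum a PL structure, so that near a stratum $S$ every adjacent stratum is the product of $S$ with an orthant (§3). The orthants carry PL structures of their own. These may be exotic in the manner of Freedman's fake $S^3\times\mathbb R$ [Fr], which leaves room for the Kirby–Siebenmann obstruction. They do not vary along $S$, however, so the defect can be repaired once, in a normal slice (§§1, 4).

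Trading an obstruction for singularities with prescribed normal models is an old idea. It underlies [GS] and [Mat], where the models are cones over homology spheres, as well as the resolution theorem of Akbulut and Taylor for PL manifolds [AT].

## 0. Transversality and product structures

This section records the two results from the structure theory of manifolds that are used in §§2 and 3. Manifolds here have no boundary.

**Definition.** A function $g\colon V\to\mathbb R$ is *transverse to $\mathbb Z$, with retraction $r$*, if the following holds. The set $H=g^{-1}(\mathbb Z)$ is a manifold, $r$ retracts a neighborhood of $H$ onto $H$, and $(r,\,g-gr)$ maps this neighborhood homeomorphically onto a neighborhood of $H\times0$ in $H\times\mathbb R$.

**Theorem A** ([KS; Essay III, §1], [Q2], [FQ; Chapter 9]). *Let $g$ be a continuous function on a closed manifold, transverse to $\mathbb Z$ near a closed set $C$. Then $g$ can be uniformly approximated by functions transverse to $\mathbb Z$, with the function and the retraction unchanged near $C$.*

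**Definition.** Let $W$ be an open neighborhood of $S=S\times0$ in $S\times\mathbb R^m$. A PL structure on $W$ *splits* at $x\in S$ if near $x$ it is the product of a PL structure on an open subset of $S$ with the standard structure on $\mathbb R^m$.

The first factor is unique, since it is the structure induced on $S$ as a subpolyhedron. So the local factors combine into a PL structure on the open set of all points of splitting.

**Theorem B.** *Let $D$ be a codimension zero submanifold of a manifold $S$, closed as a subset and with bicollared boundary. If $\dim S$ is $3$ or $4$, assume that $D$ has no compact components. Let $\Theta$ be a PL structure on an open neighborhood $W$ of $S$ in $S\times\mathbb R^m$, $m\ge5$, that splits at each point of $C=S\setminus\operatorname{Int}D$.*

*Then there is a homeomorphism $h$ of $W$ such that $h^*\Theta$ splits at each point of $S$. It can be chosen to be the identity outside a given neighborhood of $D$, and to move each $w\in W$ by less than $\delta(w)$, for a given metric and a given continuous $\delta\colon W\to(0,\infty)$.*

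For $\dim S\ge5$ this is the local Product Structure Theorem combined with the Concordance Implies Isotopy Theorem [KS; Essay I, §§4, 5]. Since we need the low dimensions too, we recall how they follow from the classification of PL structures.

The structure $\Theta$ gives a stable PL reduction of the tangent microbundle of $S$. Near $C$ this reduction comes from a PL structure $\Sigma$. The germ of $\Sigma$ at $C$ extends over $S$ so as to induce the same reduction, up to homotopy relative to $C$:

- If $\dim S\le3$, an extension exists [Mo]. Any extension will do, because the difference class lies in $H^3(D,\partial D;\mathbb Z/2)=0$.
- If $\dim S=4$, this is the smoothing theory of noncompact $4$-manifolds ([Las], [Q1], [LT]; see [FQ; §8.7]), by which every stable reduction is realized.

Now apply the Classification Theorem [KS; Essay IV, §4] to a tubular neighborhood of $S$ in $W$, which has dimension at least $5$. It shows that $\Theta$ is concordant there to $\Sigma\times\mathbb R^m$ relative to $C$. Then [KS; Essay I, Theorem 4.1] provides $h$.

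## 1. Filling a hole

This section is independent of the others. Its result is used in §4.

It is convenient to regard the domain of a resolution of $V$ as a closed subset of $V\times\mathbb R^L$, endowed with a PL structure of its own, so that the resolution is the projection. We identify $\mathbb R^L$ with $\mathbb R^L\times0\subset\mathbb R^{L+1}$. It then makes literal sense for two resolutions to *coincide* over an open set. Resolutions can be restricted to open sets, multiplied by PL manifolds, and glued when they coincide over the overlap.

Let $Q$ be either the cube $(-4,4)^k$ or its half $y_1\ge0$, where $k\ge1$. We write $|y|$ for the maximum norm.

**Lemma 1.** *For every resolution $p\colon P\to\{y\in Q:|y|>1\}$ there is a resolution of $Q$ that coincides with $p$ over $\{|y|>3\}$.*

*Proof.* If $k\le3$, then $p$ is a homeomorphism and defines a PL manifold structure. The germ of this structure at $\{|y|\ge2\}$ extends over $Q$ [Mo], and the $\mathbb R^L$-coordinate extends continuously. So let $k\ge4$.

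Choose a closed subpolyhedron $A\subset P$ with
$$p^{-1}\{|y|\ge \tfrac32\}\subset A\subset p^{-1}\{|y|\ge\tfrac54\},$$
and put $U_t=A\cap p^{-1}\{|y|<t\}$ for $\frac32<t\le4$. If $s<t$, then $U_t$ is the union of its open subsets $U_s$ and $p^{-1}\{\frac32<|y|<t\}$. Their intersection is $p^{-1}\{\frac32<|y|<s\}$. Its inclusion in the second set is a homotopy equivalence, since $p$ is cell-like. Hence $U_s\subset U_t$ is a homotopy equivalence.

The inclusion $U_2\subset U_3$ factors through a compact polyhedron. So $U_2$ has finitely many components, and their fundamental groups and homology groups are finitely generated.

Next, $U_2$ is a closed subpolyhedron of the $k$-dimensional polyhedron $p^{-1}\{1<|y|<2\}$, which is homotopy equivalent to $S^{k-1}$ or to a point. Therefore
$$H_k(U_2;G)=0\quad\text{for every abelian group }G. \tag{1}$$

We now kill the homotopy groups in the usual way (cf. [Wa]), attaching all cells by PL maps. Finitely many cells of dimension at most $k-1$ make $U_2$ into a $(k-2)$-connected polyhedron, which still satisfies (1). Its $(k-1)$-st homology group is then finitely generated and torsion-free. Attach $k$-cells along a basis of this group. The result is a contractible $k$-dimensional polyhedron $U_2\cup F$, where $F$ is the compact union of the new closed cells. By the above, $U_t\cup F$ is contractible for all $t\ge2$.

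Let $\sigma\colon Q\to Q$ be a radial map that collapses $\{|y|\le2\}$ to $0$, sends $\{|y|>2\}$ homeomorphically onto $Q\setminus 0$, and is the identity for $|y|\ge3$. Put $P'=A\cup F$, and define $p'\colon P'\to Q$ to be $\sigma p$ on $A$ and $0$ on $F$. This map is proper. Its point-inverses over $Q\setminus0$ are point-inverses of $p$. The compactum $(p')^{-1}(0)$ has the base of contractible neighborhoods $U_t\cup F$, $t>2$, so it is cell-like too. The exceptional set of $p'$ consists of $0$ and a homeomorphic copy of part of that of $p$. So it has dimension at most $k-4$.

Finally, extend the $\mathbb R^L$-coordinate from $A$ to a map $e\colon P'\to\mathbb R^L$, and let $j$ embed $P'$ in a Euclidean space. Then $(p',\,e,\,\max(0,3-|p'|)\,j)$ embeds $P'$ as required. ∎

## 2. Cubical stratifications

In this section and the next, $M$ is a closed $n$-manifold. Of the preceding material we use here only Theorem A.

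**Definition.** A map $u=(u_1,\dots,u_N)\colon M\to\mathbb R^N$ is *regular* if each $u_i$ is transverse to $\mathbb Z$, with a retraction $r_i$, and the sets $H_i=u_i^{-1}(\mathbb Z)$ and the functions $y_i=u_i-u_ir_i$ satisfy the following conditions.

- Each intersection $H_I=\bigcap_{i\in I}H_i$ is an $(n-|I|)$-manifold, possibly empty.
- For $i\ne j$, we have $y_jr_i=y_j$ and $r_ir_j=r_jr_i$ near $H_i\cap H_j$.

Let $r_I$ be the composition of the $r_i$, $i\in I$, and let $y_I=(y_i)_{i\in I}$. Then $(r_I,y_I)$ identifies a neighborhood of $H_I$ in $M$ with a neighborhood of $H_I\times0$ in $H_I\times\mathbb R^I$. In these coordinates, $r_i$ sets $y_i$ equal to zero.

**Lemma 2.** *Every map $M\to\mathbb R^N$ can be approximated by regular maps. If its first coordinate is already transverse to $\mathbb Z$, that coordinate can be kept.*

*Proof.* Suppose that $(u_1,\dots,u_{i-1})$ is regular. Let $X_d$ be the union of those $H_I$, $I\subset\{1,\dots,i-1\}$, that have dimension at most $d$; here $H_\varnothing=M$. We construct $u_i$ and $r_i$ near $X_d$ by induction on $d$, subject to the following requirement. Near each such $H_I$, in the coordinates $H_I\times\mathbb R^I$, the function $u_i$ does not depend on the second factor, and $r_i$ has the form $r\times\mathrm{id}$.

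Let $\dim H_I=d$. The set $C=H_I\cap X_{d-1}$ is the union of the $H_J$ with $J\supsetneq I$. Near such an $H_J$ we have $H_I=H_J\times\mathbb R^{J\setminus I}$. So the function already constructed is transverse to $\mathbb Z$ on $H_I$ near $C$. By Theorem A, its germ at $C$ and that of its retraction extend over $H_I$, and the extension can be taken close to the given $i$-th coordinate.

Extend both to a neighborhood of $H_I$ by the product formula. Near $C$ this agrees with the earlier definition, which obeys the same formula. Distinct $H_I$ of dimension $d$ meet only within $X_{d-1}$, so the induction step is complete. The requirement for $I=\{j\}$ gives the commutation identities. ∎

**Terminology.** Fix a regular map $u$. The letters $a,b,c$ will denote open faces of the unit cubical grid in $\mathbb R^N$ that meet $u(M)$. We write $a\le b$ if $a$ lies in the closure of $b$. Let $I(a)$ be the set of coordinates that are constant on $a$, and put
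$$S_a=u^{-1}(a),\qquad R_a=\mathbb R^{I(a)}.$$
For $a\le b$, let $O_{ab}\subset R_a$ consist of the vectors pointing from $a$ into $b$. This is an open orthant of $\mathbb R^{I(a)\setminus I(b)}$, and $O_{aa}=\{0\}$.

The $S_a$ are the *strata* of $M$, and the $O_{ab}$ are the strata of $R_a$. Near $S_a$ we have $M=S_a\times R_a$ and $S_b=S_a\times O_{ab}$. Likewise, $O_{ab}\times R_b$ is a neighborhood of $O_{ab}$ in $R_a$, and $O_{ac}=O_{ab}\times O_{bc}$ for $a\le b\le c$. In particular, the closure of each stratum is a manifold with boundary whose interior is that stratum.

The next lemma says that the transition functions of the normal bundle of $M$ can be made constant along the strata.

**Lemma 3.** *There exist a regular map $u$ and an $\mathbb R^q$-bundle $E$ over $M$ with zero section, $q\ge5$, whose total space admits a PL structure. Moreover, there are trivializations $t_a$ of $E$ over neighborhoods of the $S_a$, and continuous families $g_{ab}(y)$, $y\in O_{ab}$, of homeomorphisms of $(\mathbb R^q,0)$, such that:*

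*(a) for $a<b$, we have $t_b=g_{ab}(y)\,t_a$ over those points of some neighborhood of $S_a$ where $t_b$ is defined, $y$ being the $O_{ab}$-coordinate of the point;*

*(b) for $a<b<c$, we have $g_{ac}(y,y')=g_{bc}(y')\,g_{ab}(y)$ for all $(y,y')\in O_{ab}\times O_{bc}$ in some neighborhood of $O_{ab}$.*

*Proof.* Embed $M$ in the hyperplane $x_1=0$ of $\mathbb R^N$, with $N$ large, so that an open neighborhood $K$ of $M$ is an $\mathbb R^q$-bundle $\nu$ over $M$ ([Mi2], [Ki]). Let $\eta$ be the pullback of $\nu$ under the projection $K\to M$. After rescaling, $K$ contains all points within distance $3$ of $M$ in the maximum norm. Let $u$ be a regular map within distance $1$ of the inclusion.

Consider the space of pairs $(x,x')$ such that the segment $[x,x']$ lies in $K$. Its two projections to $K$ are homotopic. Hence there is a continuous family of isomorphisms $\omega(x,x')\colon\eta_x\to\eta_{x'}$, which we normalize so that $\omega(x,x)=\mathrm{id}$.

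Take a sequence of points in a closed unit cube contained in $K$, with only finitely many changes of value. Composing the isomorphisms $\omega$ for consecutive terms defines *transport* along this sequence, as in [Mi1]. Repeated terms do not affect it.

Fix an odd continuous function $\lambda\colon\mathbb R\to[-1,1]$ that is $0$ on $[0,\frac18]$ and $1$ on $[\frac14,\infty)$. For $j\ge0$, define $\kappa_j\colon\mathbb R^N\to\mathbb R^N$ in each coordinate by
$$e+s\ \mapsto\ e+\tfrac12\lambda(2^js),\qquad e\in\mathbb Z,\quad |s|\le\tfrac12 .$$
This map is well defined and continuous, and it preserves each closed face. Put $E=(\kappa_0u)^*\eta$. Since $\kappa_0u$ is homotopic in $K$ to the inclusion, $E$ is isomorphic to $\nu$. So its total space admits a PL structure.

Let $z_a$ be the center of $a$, and identify $\eta_{z_a}$ with $\mathbb R^q$. Let $\pi_a$ be the projection onto $a$ of the open set $a\times(-\frac18,\frac18)^{I(a)}\subset\mathbb R^N$. For $x$ in this set, the sequence $\kappa_j(\pi_ax)$, $j\ge0$, starts at $\kappa_0(x)$. It is eventually equal to $z_a$, locally uniformly in $x$. Transport along this sequence, with $x=u(m)$, defines $t_a$ on the fiber of $E$ over $m$.

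For $y\in O_{ab}$, consider the sequence $z_a+\frac12\lambda(2^jy)$, $j\in\mathbb Z$, where $\lambda$ is applied coordinatewise. It equals $z_a$ for $j\ll0$ and $z_b$ for $j\gg0$. Let $g_{ab}(y)$ be transport along it.

To prove (a), write $\|s\|$ for the distance from $s$ to $\mathbb Z$. Consider the points $x$ in the domain of $\pi_a$ such that for some $l\ge0$
$$2^l\|x_i\|>\tfrac14\ \text{ for } i\notin I(a),\qquad 2^l\|x_i\|<\tfrac18\ \text{ for } i\in I(a).$$
They form an open neighborhood of $a$. For such an $x$, the terms with $j\le l$ of the sequence defining $t_b$ are those of the sequence defining $t_a$, and the $l$-th term is $z_a$. The terms with $j\ge l$ are those of the sequence defining $g_{ab}(y)$, whose earlier terms all equal $z_a$. This gives (a).

The same argument gives (b) whenever, for some $l\in\mathbb Z$, all coordinates of $2^ly$ exceed $\frac14$ in absolute value and all coordinates of $2^ly'$ are less than $\frac18$ in absolute value. ∎

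## 3. PL structures on the strata

This section combines Lemma 3 with Theorem B. The bundle $E$ plays no further role after it.

**Theorem 2.** *For the stratification given by Lemma 3, there exist a finite set $Z\subset M$, PL structures $\Sigma_a$ on the manifolds $S_a\setminus Z$, and PL structures $\Sigma_{ab}$ on the orthants $O_{ab}$, such that for $a<b$ and for $a<b<c$, respectively,*
$$\Sigma_b=\Sigma_a\times\Sigma_{ab}\ \text{ near } S_a\setminus Z,\qquad \Sigma_{ac}=\Sigma_{ab}\times\Sigma_{bc}\ \text{ near } O_{ab}. \tag{2}$$

*Proof.* Put $E_a=R_a\times\mathbb R^q$, and regard $M\subset E$ and $R_a\subset E_a$ as zero sections. The maps $r_{I(a)}$, $y_{I(a)}$ and $t_a$ give a homeomorphism $\varphi_a$ of a neighborhood of $S_a$ in $E$ onto a neighborhood of $S_a\times0$ in $S_a\times E_a$. Similarly, the formula
$$\varphi_{ab}(y,y',v)=\bigl(y,\,(y',\,g_{ab}(y)v)\bigr),\qquad y\in O_{ab},\ y'\in R_b,$$
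identifies a neighborhood of $O_{ab}$ in $E_a$ with $O_{ab}\times E_b$. By Lemma 3,
$$\varphi_b=(\mathrm{id}\times\varphi_{ab})\,\varphi_a,\qquad \varphi_{ac}=(\mathrm{id}\times\varphi_{bc})\,\varphi_{ab}. \tag{3}$$
The first identity holds near every point of $S_b$ that is close enough to $S_a$. The second holds near every point of $O_{ac}$ that is close enough to $O_{ab}$.

We will construct PL structures on the $E_a$ and on $E$, together with the $\Sigma_{ab}$ and $\Sigma_a$, so that each $\varphi_{ab}$ is PL near $O_{ab}$ and each $\varphi_a$ is PL near $S_a\setminus Z$. Then (2) follows from (3) and the uniqueness of the first factor of a splitting. In speaking of splittings, we identify a neighborhood of the origin in $E_b$ with $\mathbb R^m$, $m\ge q\ge5$, by a chart of its PL structure.

*The spaces $E_a$.* We use induction on $|I(a)|$. So assume that the structures on $E_b$ and on its strata have been constructed for all $b>a$. Start with the standard structure on $E_a$, and treat the orthants $O_{ac}$, $c>a$, in order of increasing dimension.

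Suppose that $\varphi_{ab}$ is already PL near $O_{ab}$ for all the earlier orthants. By (3), the current structure, transferred by $\varphi_{ac}$, splits at all points of $O_{ac}$ close to some $O_{ab}$ with $a<b<c$. These orthants $O_{ab}$ make up the boundary of the connected noncompact manifold
$$Y=\overline{O_{ac}}\setminus\{0\}.$$
Choose a collar of $\partial Y$, closed in $Y$ and with bicollared frontier, so thin that the structure splits at all its points off $\partial Y$. Let $D$ be the closure in $Y$ of the complement of this collar. Then $D$ is homeomorphic to $Y$, so it has no compact components.

The set $D$ and the union of the earlier orthants are disjoint closed subsets of $E_a\setminus\{0\}$. So $D$ has a neighborhood whose closure misses the earlier orthants. Apply Theorem B with $S=O_{ac}$ and with this neighborhood. Take $\delta(w)$ less than half the distance from $w$ to the complement of $W$ in $E_a$.

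The resulting $h$ extends by the identity to a homeomorphism of $E_a$, which is the identity near the earlier orthants. Pull the current structure back by $h$. The new structure makes $\varphi_{ac}$ PL near $O_{ac}$, for some PL structure $\Sigma_{ac}$, and it retains the properties achieved earlier.

*The space $E$.* Start with any PL structure on $E$ and with $Z=\varnothing$. Treat the strata $S_b$ in order of increasing dimension, and put $Y=\overline{S_b}\setminus Z$. By (3), the current structure splits at the points of $S_b$ near $\partial Y$. Choose $D\cong Y$ as before. It has finitely many components.

If $\dim S_b$ is $3$ or $4$, add to $Z$ one interior point of each component of $D$. Then Theorem B applies to $D\setminus Z\subset S_b\setminus Z$. The set $D\setminus Z$ is closed in $E\setminus Z$, and it misses the union of the earlier strata, which is closed. So, as above, we can change the structure on $E$ so that it splits along $S_b\setminus Z$, without changing it near $S_a\setminus Z$ for any earlier $a$. There are finitely many strata, so $Z$ is finite. ∎

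*Remark.* Theorem 2 does not claim that $\Sigma_{ab}$ extends to a triangulation of the closed orthant. When $O_{ab}$ has dimension $4$, its structure need not be conical at the origin. Lemma 1 requires no such property.

## 4. Assembling the resolution

This section deduces Theorem 1 from Lemma 1 and Theorem 2. We may assume that $n\ge4$. Until the last paragraph of the proof, $M$ is closed.

*Proof of Theorem 1.* By compactness, there is $\delta\in(0,\frac12)$ with the following property. For each $I$, the map $(r_I,y_I)$ identifies the set where $\|u_i\|<\delta$ for all $i\in I$ with $H_I\times(-\delta,\delta)^I$, and the commutation identities for indices in $I$ hold on this set. For $j\notin I$, the function $\min(\|u_j\|,\delta)$ is then independent of the second factor.

For $x\in M$, let $d_1(x)\le d_2(x)\le\cdots$ be the numbers $\|u_i(x)\|$ arranged in increasing order. For $y\in R_a$, define $d_l(y)$ in the same way from the numbers $|y_i|$. Missing terms are $+\infty$. Choose disjoint closed coordinate cubes $D_z$ centered at the points $z\in Z$, each in the stratum containing $z$.

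*Step 1: tubes.* We choose positive numbers $\varepsilon_n,\dots,\varepsilon_1$, in this order. If $|I(a)|=k\ge1$, put
$$Q_a=(-4\varepsilon_k,4\varepsilon_k)^{I(a)}\subset R_a .$$
Below, $V$ stands for $M$ or for any of the cubes $Q_a$. Its strata are the $S_b$, respectively the $O_{ab}\cap Q_a$. We call $b$ the *label* of such a stratum; its codimension is $|I(b)|$.

For a stratum $S$ of codimension $k$ with label $b$, let
$$S^\circ=\{x\in S: d_l(x)>\varepsilon_l\text{ for } k<l\le n\}.$$
Let $S^*$ be $S^\circ$ with the cubes $D_z$ removed; in $Q_a$ there is nothing to remove. For $k\ge 1$, the *tube* of $S$ is the open subset $S^*\times Q_b$ of $V$. We take $\varepsilon_k$ so small that:

1. $4\varepsilon_k<\varepsilon_{k+1}$, where $\varepsilon_{n+1}=\delta$;
2. $d_k>4\varepsilon_k$ on each $D_z$ that lies in a stratum of codimension less than $k$;
3. the product relations (2) along each stratum of codimension $k$, in each $V$, hold throughout its tube.

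Condition 3 is vacuous for the origin of a cube. For the other strata it can be met because $S^*$ is determined by the earlier choices and has compact closure in $S_b\setminus Z$, respectively in $O_{ab}$.

If $z\in Z$ lies in a stratum of codimension $k$, put
$$B_z=D_z\times[-3\varepsilon_k,3\varepsilon_k]^k\subset M,$$
which means $D_z$ when $k=0$. By conditions 1 and 2, the $n$-cubes $B_z$ are pairwise disjoint, and $B_z$ misses all tubes of codimension at least $k$.

Let $V^{(k)}$ be the open subset of $V$ obtained as follows. Take the set where $d_l>\varepsilon_l$ for $k<l\le n$, and remove those $B_z$ for which $z$ lies in a stratum of codimension at most $k$.

If $x\in V^{(k)}$ and $d_k(x)<4\varepsilon_k$, then $d_k(x)<d_{k+1}(x)$. So $x$ lies in $S^\circ\times Q_b$ for a unique stratum $S$ of codimension $k$. It follows that the tubes of codimension $k$ are disjoint, and that $V^{(k)}$ is the union of these tubes and the open set
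$$V^{(k)}\cap\{d_k>3\varepsilon_k\}\subset V^{(k-1)}.$$
Also, a tube $S^*\times Q_a$ of codimension greater than $k$ meets $V^{(k)}$ exactly in $S^*\times Q_a^{(k)}$.

*Step 2: induction on codimension.* We construct resolutions $p_V^{(k)}$ of $V^{(k)}$, for all $V$ at once, with the following property.

$(*)$ For each tube $S^*\times Q_a\subset V$ of codimension greater than $k$, the resolution $p_V^{(k)}$ coincides over $S^*\times Q_a^{(k)}$ with $\mathrm{id}_{S^*}\times p_{Q_a}^{(k)}$.

Here $S^*$ carries the PL structure given by Theorem 2.

The set $V^{(0)}$ lies in the strata of codimension zero and misses $Z$. Let $p_V^{(0)}$ be its identity map, with the PL structure given by Theorem 2. Then $(*)$ holds by condition 3.

Suppose that the $p_V^{(k-1)}$ have been constructed. If $|I(b)|=k$, then $Q_b^{(k-1)}=\{y\in Q_b:|y|>\varepsilon_k\}$. By Lemma 1, there is a resolution $q_b$ of $Q_b$ that coincides with $p_{Q_b}^{(k-1)}$ over $\{|y|>3\varepsilon_k\}$. Fix one such $q_b$ for each label $b$, and put
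$$p_V^{(k)}=\begin{cases}\mathrm{id}_{S^*}\times q_b&\text{over each tube } S^*\times Q_b\text{ of codimension } k,\\[2pt] p_V^{(k-1)}&\text{over } V^{(k)}\cap\{d_k>3\varepsilon_k\}.\end{cases}$$
By $(*)$ for $k-1$, the two definitions coincide over the overlap.

To check $(*)$ for $k$, consider a tube $S^*\times Q_a$ of codimension greater than $k$. Within it, the tubes of codimension $k$ of $V$ are the products of $S^*$ with the tubes of codimension $k$ of $Q_a$, and they have the same labels. By condition 3, the PL structures on the corresponding strata are the product structures. Since $q_b$ depends only on the label, the modification made in $V$ is the product of $S^*$ with the modification made in $Q_a$. This proves $(*)$.

*Step 3: the remaining holes.* We have obtained a resolution of
$$M^{(n)}=M\setminus\bigcup_{z\in Z}B_z .$$
The cubes $B_z$ lie in slightly larger open cubes, which are still disjoint. Applying Lemma 1 in each of them, we get a resolution of $M$. Its domain is compact, because the map is proper.

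Finally, suppose that $\partial M\ne\varnothing$, and let $\widehat M$ be the double of $M$. A bicollar of $\partial M$ gives a function $u_1\colon\widehat M\to[-\frac12,\frac12]$, transverse to $\mathbb Z$, with $M=\{u_1\ge0\}$ and $\partial M=\{u_1=0\}$. By Lemma 2, we can use it as the first coordinate of $u$ in the proof of Lemma 3 for $\widehat M$. Then $M$ is a union of strata.

Apply Theorem 2 to $\widehat M$, and carry out Steps 1–3 using only the strata that lie in $M$. Whenever $1\in I(a)$, replace $Q_a$ by its half $y_1\ge0$, and do the same with $B_z$ for $z\in\partial M$. Lemma 1 was proved for half-cubes as well, so the construction yields a resolution of $M$. ∎

The exceptional set of a resolution of a non-triangulable $4$-manifold is nonempty. Thus codimension $4$ cannot be improved in general. For $n\ge5$, on the other hand, the obstruction to triangulation lies in degree $5$ ([GS], [Mat]).

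**Problem.** Does every closed manifold of dimension $n\ge5$ have a polyhedral resolution that is one-to-one over the complement of a closed set of dimension at most $n-5$?
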